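\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1.}}

\begin{document}
\title[Vortex strings through cusps]{Vortex strings in the abelian Higgs model
after the formation of cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
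We prove that vortex lines of the abelian Higgs model continue to follow the
Nambu-Goto motion after the string has become singular, provided that the
singularities are cusps satisfying an explicit open condition. For an open set
of closed strings that form cusps in every period, this gives convergence for
all time. The proof rests on a compactness theorem that holds for every coupling
constant and all solutions of bounded energy: every limit of the stress-energy
tensor is a superposition of relativistic string elements.
\end{abstract}
\maketitle

\section{Introduction}

Nielsen and Olesen \cite{NO} proposed that thin vortex lines of the abelian
Higgs model in $\R^{1+3}$ move like Nambu-Goto strings. Czubak and Jerrard
\cite{CJ} proved this for strings starting from rest, under a hypothesis on the
$2$-dimensional model, for as long as the worldsheet is a smooth embedded
timelike surface. In this paper we show that the Nambu-Goto description survives
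a large class of singularities, and that for an open set of singular strings it
is valid for all time.

The singularities in question are {\em cusps}, points where the string reaches
the speed of light and folds back on itself \cite{KT,Tu}. They form for an open
set of smooth initial data \cite{JNO}, and since the motion of a closed string
is periodic, they then recur in every period. The theory of cosmic strings
\cite{VS} assumes that a loop which does not cross itself survives a great many
periods. But near a cusp the two branches of the vortex line overlap, and the
approximation by a thin string fails. Simulations of single cusps indicate that
little energy is lost \cite{OB}, while the accuracy of the Nambu-Goto
description for loops has long been debated; see \cite{VAH,BP}.

The rigorous results on strings and interfaces in hyperbolic equations, such as
\cite{Je,CJ,DJM}, stop before the first singularity. An exception is the work of
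Bellettini, Novaga and Orlandi \cite{BNO} on non-gauged models. They show that
the stress-energy tensor converges to a stationary Lorentzian varifold, but they
assume, among other things, density bounds that force the limit to be
rectifiable. In elliptic and parabolic problems such information comes from a
monotonicity formula, and none is known here. As far as we know, there is no
earlier unconditional result of either kind: convergence to a generalized
surface for arbitrary data, or convergence to a given string past a cusp.

Our argument has two parts. We first show that every limit of solutions is what
we call a {\em string fluid}. The main point is that a conserved stress which
does not resemble that of a string cannot concentrate faster than a domain wall,
and hence cannot reach the energy density of a vortex core. We prove this by
following the stress from scale $1$ to scale $\e$ with the heat flow. The idea
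that a differential constraint limits the concentration of a measure comes from
\cite{DR,ADHR}, and martingale and heat flow arguments of this kind appear in
\cite{ASW,St,FT}. We then prove a uniqueness theorem for string fluids. At
regular points this is a relative energy argument, in the spirit of Brenier's
Eulerian formulation of strings \cite{Br} and of the work of Jerrard and Smets
\cite{JS} on the binormal flow. At a cusp we use a singular relative energy,
built from an explicit self-similar family of strings.

Before stating the results we describe the model, the string, the string tension
and string fluids.

\subsection{The abelian Higgs model}
Let $\eta=\operatorname{diag}(-1,1,1,1)$, $D=d-iA$, $F=dA$ and
$\ip{f,g}=\operatorname{Re}(f\bar g)$. For $\lambda>0$ and $0<\e\ll1$ the
Lagrangian is
\[
\mathcal L=\frac12\ip{D_\alpha\vp,D^\alpha\vp}
+\frac{\e^2}4F_{\alpha\beta}F^{\alpha\beta}+\frac\lambda{8\e^2}(|\vp|^2-1)^2,
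\]
and the equations of motion are
\begin{equation}\label{ahm}
D_\alpha D^\alpha\vp=\frac\lambda{2\e^2}(|\vp|^2-1)\vp,\qquad
\e^2\partial^\alpha F_{\alpha\beta}+j_\beta=0,\qquad j:=\ip{i\vp,D\vp}.
\end{equation}
By a {\em solution} we mean a smooth solution on $\R^{1+3}$ with finite energy.
Smooth data that satisfy Gauss's law $\e^2\partial_iF_{0i}=j_0$, and whose energy
density has compact support, generate such a solution; see \cite{EM,Ke} and
\cite[Sections 1.6, 1.7]{CJ}.

The stress-energy tensor and the vorticity $\omega=\frac12d(j+A)$ are
\begin{align*}
T_{\alpha\beta}&=\ip{D_\alpha\vp,D_\beta\vp}
+\e^2F_{\alpha\gamma}F_\beta{}^\gamma-\eta_{\alpha\beta}\mathcal L,\\
\omega_{\alpha\beta}&=\ip{iD_\alpha\vp,D_\beta\vp}
+\tfrac12(1-|\vp|^2)F_{\alpha\beta}.
\end{align*}
Let $J^{\alpha\beta}$ be the antisymmetric tensor dual to $\omega$, with the
sign fixed by $J^{03}=\omega_{12}$. For a solution, $T$ and $J$ are divergence
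free, $|T|+|J|\le CT^{00}$, and $\int_{\R^3}T^{00}$ is independent of time.

\subsection{The Nambu-Goto string and its cusps}
A closed string of energy $L$ is a map
\[
H(t,\sigma)=(t,h(t,\sigma)),\qquad h=\tfrac12\big(a(u)+b(v)\big),\qquad
u=t+\sigma,\quad v=t-\sigma,
\]
on $\R\times(\R/L\Z)$. Here $a,b:\R\to\R^3$ are smooth, $|a'|=|b'|=1$, and
$a',b'$ are $L$-periodic with the same mean. We write $\Gamma$ for the image of
$H$. The vectors $H_t-H_\sigma=(1,b')$ and $H_t+H_\sigma=(1,a')$ are null, and
$H$ is a timelike immersion exactly where $a'(u)\ne b'(v)$.

A point of $\Gamma$ is {\em regular} if it has a single preimage and
$a'(u)\ne b'(v)$ there. It is a {\em cusp} if it has a single preimage, at which
$a'(u)=b'(v)$ and the vectors $\sfa=a''(u)$, $\sfb=b''(v)$ are linearly
independent, and if all other nearby points of $\Gamma$ are regular. (The last
condition is automatic when $H$ is injective.) Let $\theta\in(0,\pi)$ be the
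angle between $\sfa$ and $\sfb$. We call the cusp {\em wide} if
\begin{equation}\label{wide}
c_0:=\frac1{2\sqrt{|\sfa||\sfb|}}
\left(\frac{|\sfa|+|\sfb|}{\sin(\theta/2)}
+\frac{|\sfa+\sfb|}{\cos(\theta/2)}\right)<3.
\end{equation}
For example, if $|\sfa|=|\sfb|$ this says that $\theta>\pi/3$. If
$\theta=\pi/2$, it holds whenever $\frac13\le|\sfa|/|\sfb|\le3$.

We denote by $\Sigma$ the closed set of points of $\Gamma\cap\{x^0\ge0\}$ that
are neither regular points nor wide cusps.

\subsection{The Euclidean model in 2 dimensions}
The energy density of a configuration $U=(\vp,A)$ on $\R^2$ is
\[
e^\nu(U)=\frac12\big(|D_1\vp|^2+|D_2\vp|^2\big)+\frac{\e^2}2F_{12}^2
+\frac\lambda{8\e^2}(|\vp|^2-1)^2 .
\]
We have $|\omega_{12}|\le Ce^\nu$, and $\int\omega_{12}\in\pi\Z$ when the energy
$E(U)=\int e^\nu$ is finite. As in \cite{CJ}, let $\cE_n$ be the infimum of
$E(U)$ over $H^1_{loc}$ configurations with $\int\omega_{12}=\pi n$. It does not
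depend on $\e$, and $\cE_{-n}=\cE_n$. The optimal tension per unit winding is
\[
\mu:=\inf_{n\ge1}\cE_n/n>0 .
\]

\subsection{String fluids}
Given solutions $(\vp_\e,A_\e)$ and integers $1\le m_\e\le\e^{-1/4}$, which play
the role of winding numbers, we combine stress and vorticity in a single
nonsymmetric tensor:
\begin{equation}\label{S}
S_\e:=\frac1{m_\e}\Big(\frac T\mu+\frac J\pi\Big),\qquad e_\e:=S_\e^{00}.
\end{equation}
It satisfies
$\partial_\alpha S_\e^{\alpha\beta}=\partial_\beta S_\e^{\alpha\beta}=0$.

For $p,q\in S^2$ we always write $P=(1,p)$ and $Q=(1,q)$. A {\em string fluid}
is a nonnegative Radon measure $\nu$ on $\R^{1+3}\times S^2\times S^2$ such that
the tensor-valued measure $S=\int_{S^2\times S^2}P\otimes Q\,d\nu$ on $\R^{1+3}$
is divergence free in both indices. Equivalently,
\begin{equation}\label{fluid}
\int\eta(\nabla_PX,Q)\,d\nu=\int\eta(\nabla_QX,P)\,d\nu=0
\quad\text{for all }X\in C^1_c(\R^{1+3};\R^{1+3}).
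\end{equation}
The image $\nu_\Gamma$ of $dt\,d\sigma$ under $(H,b'(v),a'(u))$ is a string
fluid, since $(\partial_t-\partial_\sigma)u=(\partial_t+\partial_\sigma)v=0$.
Its tensor is
\[
S_\Gamma=H_\#\big[(H_t\otimes H_t-H_\sigma\otimes H_\sigma
+H_t\otimes H_\sigma-H_\sigma\otimes H_t)\,dt\,d\sigma\big].
\]
The symmetric part is the Nambu-Goto stress tensor, and the antisymmetric part
is the oriented worldsheet.

We say that the solutions are {\em close to $\Gamma$ at time $t$} if
$\int_{\R^3}e_\e\to L$ and, as measures on $\{t\}\times\R^3$,
\begin{equation}\label{close}
\Big(\frac{T^{00}}{\mu m_\e},\ \frac{T^{0i}}{\mu m_\e},\
\frac{J^{0i}}{\pi m_\e}\Big)\ \rightharpoonup\
h(t,\cdot)_\#\big[(1,\ h_t^i,\ h_\sigma^i)\,d\sigma\big]
\qquad\text{as }\e\to0 .
\end{equation}
That is, their energy, momentum and vorticity converge to those of the string.

\subsection{Main theorems}
We write $\cC^+(\cdot)$ and $\cC^-(\cdot)$ for the closed causal future and
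past of a point or set.

\begin{thm}\label{main}
Let $\lambda>0$, and let $\Gamma$ be a closed string all of whose points at time
$0$ are regular.
\begin{enumerate}
\item For every family of solutions that is close to $\Gamma$ at time $0$,
\[
S_\e\rightharpoonup S_\Gamma\qquad\text{in }\{x^0>0\}\setminus\cC^+(\Sigma).
\]
In particular, if the only singularities of $\Gamma$ in $\{0\le x^0<t_*\}$ are
wide cusps, then the solutions are close to $\Gamma$ at every time
$t\in[0,t_*]$.
\item Such families exist. If $\mu=\cE_m/m$ for some $m$, one can take
$m_\e\equiv m$.
\end{enumerate}
\end{thm}

\begin{cor}\label{alltime}
There is a nonempty set of closed strings, open with respect to the $C^2$ norm
of $(a,b)$, that have cusps in every period and for which every family of
solutions close to $\Gamma$ at time $0$ is close to $\Gamma$ at all times
$t\ge0$.
\end{cor}

Thus the number of periods for which such a loop survives tends to infinity as
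its thickness tends to zero. The compactness theorem behind these results makes
no assumption on the form of the data.

\begin{thm}\label{compact}
Let $\lambda>0$, and let $(\vp_\e,A_\e)$ be any solutions with
$\sup_\e\int_{\R^3}e_\e<\infty$. Then every weak limit of $S_\e$ as $\e\to0$ is
the tensor of a string fluid.
\end{thm}

\begin{rem}
If $\lambda=1$, then $\cE_n=\pi|n|$ by \cite{JT}, and every winding number $m$
is allowed in Theorem \ref{main}. For large $\lambda$, $m=1$ is allowed. Indeed,
$\cE_n$ is then not attained for $|n|\ge2$, by work of Rivi\`ere \cite{Ri}; see
\cite[Section 1.3]{CJ}. By \cite[Theorem 4.1]{CJ}, this implies that
$\cE_n\ge\sum\cE_{n_j}$ for some splitting $n=\sum n_j$ with at least two
nonzero terms. Each such term has energy at least $\mu$, so the splitting can be
repeated only finitely often, and $\cE_n\ge|n|\cE_1$. The same reasoning applies
to every $\lambda>1$ for which the conjecture of Jaffe and Taubes \cite{JT}
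holds. For other $\lambda$, the winding numbers in Theorem \ref{main} may have
to tend to infinity.
\end{rem}

\begin{rem}
Theorem \ref{main} allows any initial velocity and requires no rate in
\eqref{close}. It gives no rate either, whereas \cite{CJ} obtains errors of
order $\e^2$ up to the first singularity. It says nothing about the future of a
self-intersection, where reconnection is expected, or of a cusp that is not
wide. We do not know whether \eqref{wide} is necessary. The number $3$ enters
because the relative energy that a cusp can release at time $s$ after its
formation is $O(s^3)$, while our estimate lets it grow with exponent $c_0$.
\end{rem}

\begin{rem}
For $p\ne q$, the symmetric part of $P\otimes Q$ is a multiple of the Minkowski
projection onto the timelike plane spanned by $P$ and $Q$. The case $p=q$ is the
null limit of such planes. So Theorem \ref{compact} says in particular that the
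limiting stress-energy tensor is that of a stationary Lorentzian $2$-varifold,
as studied in \cite{BNO2}. One cannot expect it to be rectifiable, since
radiation is allowed.
\end{rem}

\subsection{Some notation}
Norms, gradients, balls, dot products and the Laplacian $\Delta$ are Euclidean.
For a tensor $S$, vectors $N,M$ and a bilinear form $\Xi$, we write
$S(N,M)=S^{\alpha\beta}N_\alpha M_\beta$ and
$\Xi:S=\Xi_{\alpha\beta}S^{\alpha\beta}$. We call $\Xi$ {\em admissible} if
$\Xi:(P\otimes Q)\ge0$ for all $p,q\in S^2$. The heat kernel on $\R^4$ is
$G_s=(4\pi s)^{-2}e^{-|x|^2/4s}$. A {\em slab} is a set $I\times\R^3$ with $I$ a
bounded interval. Positive and negative parts are $r_+$ and $r_-$. Constants may
depend on $\lambda$ but never on $\e$.

\subsection{Organization of this paper}
Section \ref{S:2d} contains what we need about the $2$-dimensional model, and
Section \ref{S:small} treats regions of small energy. These are combined in
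Section \ref{S:limit} to prove Theorem \ref{compact}. Section \ref{S:unique}
proves uniqueness for string fluids. Theorem \ref{main} and Corollary
\ref{alltime} are proved in Section \ref{S:proof}.

\section{Energy and vorticity in 2 dimensions}\label{S:2d}

The main result of this section is a local lower bound with the sharp constant.
For $\lambda=1$ it follows from Bogomol'nyi's pointwise inequality.

\begin{prop}\label{disc}
If $U$ is smooth near a closed disc $B$ of radius $R\ge\e$, then
\[
\frac\mu\pi\Big|\int_B\omega_{12}\Big|\le\int_Be^\nu+C\e\int_{\partial B}e^\nu .
\]
\end{prop}

We use a variant of the extension in \cite[Section 3.2]{CJ}, which does not
require the boundary energy to be small.

\begin{lem}\label{cap}
Let $\e=1$, $R\ge1$, and let $U$ be smooth near $\bar B_R$. After a change of
gauge, $U|_{B_R}$ has a locally Lipschitz extension $\tilde U$ to $\R^2$, smooth
and with zero energy density outside $\bar B_{R+1}$, such that
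$\int_{\R^2\setminus B_R}e^\nu(\tilde U)\le C\int_{\partial B_R}e^\nu(U)$.
\end{lem}

\begin{proof}
We may assume that the radial component of $A$ vanishes on $\partial B_R$. Let
$D_\parallel$ be the covariant derivative along this circle, and divide the
circle into arcs of length between $1$ and $2$. Since
$|\partial_\parallel|\vp||\le|D_\parallel\vp|$, there is $c>0$ such that
$\frac12\le|\vp|\le\frac32$ on every arc that carries energy less than $c$. Set
$\psi=\vp/|\vp|$ on these arcs, and extend $\psi$ over the others with
$|\psi|=1$ and $|D_\parallel\psi|\le\pi$. Each of the latter carries energy at
least $c$, and $|\vp|^4\le C(1+e^\nu)$. Hence, for $0\le t\le1$,
\[
\int_{\partial B_R}(1+|\vp|^2)|D_\parallel\psi|^2+|\vp-\psi|^2
+\big(|(1-t)\vp+t\psi|^2-1\big)^2\le C\int_{\partial B_R}e^\nu .
\]
By approximation in $H^1$ we may take $\psi$ smooth. For $r>R$ let
$t=\min\{r-R,1\}$ and
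\[
\tilde\vp=(1-t)\vp+t\psi,\qquad \tilde A=A+t\ip{i\psi,D\psi},
\]
where the functions and forms on the right are pulled back from $\partial B_R$
by radial projection. The energy density vanishes where $t=1$. Elsewhere
$|\tilde F_{12}|\le|D_\parallel\psi|$ and
$|\tilde D\tilde\vp|\le|\vp-\psi|+|D_\parallel\vp|+(2+|\vp|)|D_\parallel\psi|$.
The estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disc}]
By scaling we may take $\e=1$. We have $\int_{\R^2}\omega_{12}(\tilde U)=\pi n$
for some $n$, and $\mu|n|\le E(\tilde U)$. The contributions of
$\R^2\setminus B$ to both integrals are bounded by $C\int_{\partial B}e^\nu$.
\end{proof}

Applying this in an arbitrary Lorentz frame, we find that $S_\e$ is almost
positive at scales larger than $\e$.

\begin{lem}\label{positive}
Assume the hypotheses of Theorem \ref{compact}. Let $N,M$ be non-parallel future
null vectors, and let $\Omega$ be a slab. Then for $s\ge\e^2$,
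\[
\int_\Omega\big(G_s*S_\e(N,M)\big)_-\le C(\e^2/s)^{1/4}.
\]
\end{lem}

\begin{proof}
After multiplying $N$ and $M$ by positive constants, we can choose an oriented
Lorentz frame in which they are $(1,0,0,\pm1)$. In this frame
\[
T(N,M)=T_{00}-T_{33}=2e^\nu+\e^2F_{03}^2,\qquad J(N,M)=2\omega_{12},
\]
where $e^\nu$ is the energy density of the restriction to planes parallel to the
$(x^1,x^2)$ plane. Let $k_R$ and $k_R'$ be the uniform probability measures on
the disc and the circle of radius $R\ge\e$ in that plane. Proposition \ref{disc}
gives $k_R*S_\e(N,M)\ge-C(\e/R)\,k_R'*e_\e$. Also
$\|G_s-G_s*k_R\|_{L^1}\le CR/\sqrt s$. So the integral is at most
$C(\e/R+R/\sqrt s)$, and we take $R^2=\e\sqrt s$.
\end{proof}

The last lemma is needed only to construct initial data.

\begin{lem}\label{almostmin}
Let $\e=1$, $m\ge1$ and $0<\kappa\le1$. There is a smooth $U$ with compactly
supported energy density, $\int\omega_{12}=\pi m$ and $E(U)\le\cE_m+\kappa$. It
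satisfies
\begin{gather}
\Big|\int T^U_{ab}\Big|\le C\sqrt{\kappa E(U)},\qquad
T^U_{ab}:=\ip{D_a\vp,D_b\vp}+(F_{12}^2-e^\nu)\delta_{ab},\label{virial}\\
\Big|\int F_{12}\curl w-j\cdot w\Big|^2\le2\kappa\int(\curl w)^2+|\vp|^2|w|^2
\label{maxwell}
\end{gather}
for all smooth $1$-forms $w$ with compact support.
\end{lem}

\begin{proof}
Take an almost minimizing configuration and a disc outside which its energy is
small. Approximate it in $H^1$ on a larger disc by a smooth configuration, and
choose a circle between the two discs on which the energy is small. Apply Lemma
\ref{cap} and smooth the result. The total vorticity changes by a small amount,
and so not at all. This gives $U$.

Under pullback by a linear map near the identity, $E(U)$ has first derivative
$\int T^U$ and second derivative bounded by $CE(U)$. It cannot decrease by more
than $\kappa$, and \eqref{virial} follows. For the same reason the quadratic
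polynomial $t\mapsto E(\vp,A+tw)-E(U)$ is bounded below by $-\kappa$, which is
\eqref{maxwell}.
\end{proof}

\section{Solutions of small energy}\label{S:small}

In this section $\e=1$, $S=T/\mu+J/\pi$ and $e=S^{00}$. We show that where the
energy is small, the average of $S$ behaves like that of a gas of free
particles.

\begin{prop}\label{small}
Let $\Xi$ be admissible and $\delta>0$. Suppose that a solution satisfies
$E:=\int_{B_\rho}T^{00}\le1$ on a ball $B_\rho\subset\R^4$. Then for all
$\psi\in C_c^\infty(B_\rho)$ with $|\psi|\le1$,
\[
\int\psi^2\,\Xi:S\ \ge\ -\delta\int\psi^2e-C_\delta\int|\nabla\psi|^2e
-C_{\delta,\rho}\,E\int_{B_\rho}e .
\]
The constant $C_\delta$ does not depend on $\rho$.
\end{prop}

Write $v=\frac12(|\vp|^2-1)$ and $D\vp=X-iY$ with $X,Y$ real, and set
$W=(v,X,Y,F)$. Then $|W|^2$ is comparable to $e$, and $S$ is a quadratic form in
$W$ with constant coefficients. In particular $\omega=-X\wedge Y-vF$. Let
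$\mathcal Q(W)=\Xi:S$, extended to complex $W$ as a Hermitian form. We
abbreviate by $\mathcal P(\partial)W=0$ the linearization of \eqref{ahm} at
$\vp=1$:
\begin{equation}\label{linear}
\begin{gathered}
dv=X,\qquad dX=0,\qquad\partial^\alpha X_\alpha=\lambda v,\\
dY=F,\qquad\partial^\alpha Y_\alpha=0,\qquad dF=0,\qquad
\partial^\alpha F_{\alpha\beta}=Y_\beta .
\end{gathered}
\end{equation}
The next lemma is a G\aa rding inequality, of the kind familiar from compensated
compactness.

\begin{lem}\label{garding}
For every $\delta>0$ there is $C_\delta$ such that for all $k\in\R^4$ and
complex $W$,
\[
\mathcal Q(W)\ge-\delta|W|^2-C_\delta\frac{|\mathcal P(ik)W|^2}{1+|k|^2}.
\]
\end{lem}

\begin{proof}
If not, compactness gives $W$ with $\mathcal Q(W)<0$ that is annihilated either
by $\mathcal P(ik)$ for some $k$, or by the principal part of $\mathcal P(ik)$
for some $k\ne0$.

In the first case $X=ikv$, $F=ik\wedge Y$ and $\eta(k,Y)=0$. Moreover $v=0$
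unless $\eta(k,k)=-\lambda$, and $Y=0$ unless $\eta(k,k)=-1$. Substituting, we
find that the Hermitian forms corresponding to $\mathcal L$ and $\omega$ vanish,
and that
\[
T=\big(|v|^2+\eta(Y,\bar Y)\big)\,k\otimes k .
\]
In the second case $v=0$, and $W=0$ unless $k$ is null. If $k$ is null, then
$X=c_1k$, $Y=c_2k$ and $F=k\wedge f$ with $\eta(k,f)=0$. Again $\omega$ gives
zero, and
\[
T=\big(|c_1|^2+|c_2|^2+\eta(f,\bar f)\big)\,k\otimes k .
\]
In both cases $S=c\,k\otimes k$, with $c\ge0$ and $k$ causal. Since $k$ or $-k$
is a sum of future null vectors, $\Xi:S\ge0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
In this proof all norms are taken over $B_\rho$. In the Euclidean Coulomb gauge
with vanishing normal component on $\partial B_\rho$, we have
$\|A\|_4\le C_\rho\|A\|_{H^1}\le C_\rho\|F\|_2\le C_\rho E^{1/2}$. The potential
bounds $\|\vp\|_4$, so
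\[
\|d\vp\|_2\le\|D\vp\|_2+\|A\|_4\|\vp\|_4\le C_\rho E^{1/2}.
\]
Also $\||\vp|-1\|_2\le CE^{1/2}$. By the Sobolev-Poincar\'e inequality, after a
constant change of gauge, $\|\vp-1\|_4\le C_\rho E^{1/2}$.

The equations \eqref{ahm}, together with the identities $dv=\ip{\vp,D\vp}$,
$[D_\alpha,D_\beta]\vp=-iF_{\alpha\beta}\vp$ and $dF=0$, give the pointwise
bound $|\mathcal P(\partial)W|\le C(|A|+|\vp-1|)|W|$. Since
$L^{4/3}(\R^4)\subset H^{-1}(\R^4)$,
\[
\|\mathcal P(\partial)(\psi W)\|_{H^{-1}(\R^4)}
\le C\big\||\nabla\psi|\,W\big\|_2+C_\rho E^{1/2}\|W\|_2 .
\]
Now apply Lemma \ref{garding} to the Fourier transform of $\psi W$.
\end{proof}

\section{Limits of solutions}\label{S:limit}

In this section we prove Theorem \ref{compact}. Its content is the following.

\begin{prop}\label{limitpos}
Under the hypotheses of Theorem \ref{compact}, every weak limit $\bar S$ of
$S_\e$ satisfies $\Xi:\bar S\ge0$ for all admissible $\Xi$.
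\end{prop}

\begin{proof}[Proof of Theorem \ref{compact}]
The limit $\bar S$ is divergence free in both indices, and
$|\bar S|\le C\bar S^{00}$. Apply Proposition \ref{limitpos} to a countable
dense set of admissible forms. By the separation theorem, the density
$d\bar S/d\bar S^{00}$ lies almost everywhere in the compact convex hull of
$\{P\otimes Q:p,q\in S^2\}$. It is therefore the barycenter of a probability
measure $\nu_x$ on $S^2\times S^2$, which can be chosen to depend measurably on
$x$. We take $d\nu=d\nu_x\,d\bar S^{00}$.
\end{proof}

We fix an admissible $\Xi$, a number $\delta>0$, and $C_0$ such that
$|S_\e|\le C_0e_\e$. The next lemma says that a positive tensor which violates
the desired inequality involves at least three directions.

\begin{lem}\label{algebra}
There are constants $K_0,C$ and finitely many pairs $N_i,M_i$ of non-parallel
future null vectors such that the matrix
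\[
R(\Theta):=\big(I+K_0(\Theta\Theta^T+\Theta^T\Theta)\big)^{-1}
\]
satisfies $\tr R(\Theta)\le\frac54+C\sum_i\Theta(N_i,M_i)_-$ whenever
$|\Theta|\le C_0$ and $\Xi:\Theta\le-\delta$.
\end{lem}

\begin{proof}
Suppose that $\Xi:\Theta<0$, and that $\Theta(N,M)\ge0$ for all non-parallel
future null $N,M$, and hence for all future causal $N,M$. We claim that the rows
and columns of $\Theta$ do not lie in a plane $V$. If they do, and $V$ is spanned
by future null vectors $\ell_1,\ell_2$, then
$\Theta=\sum c_{ij}\ell_i\otimes\ell_j$. Taking $N,M\in\{\ell_1,\ell_2\}$ shows
that $c_{ij}\ge0$. If $V$ is not timelike, its causal vectors lie on one null
line $\R\ell$. The vectors $\Theta(\cdot,N)$ and $\Theta(N,\cdot)$ are causal
for causal $N$, so $\Theta=c\,\ell\otimes\ell$ with $c\ge0$. Either way
$\Xi:\Theta\ge0$, which proves the claim.

For such $\Theta$, then, $\tr R(\Theta)$ decreases to a limit at most $1$ as
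$K_0\to\infty$. Thus the compact set in the statement is covered by open sets of
the form $\{\tr R(\Theta)<\frac54\}$ and $\{\Theta(N,M)<-c\}$ with $c>0$. Take a
finite subcover and the largest $K_0$ that occurs, and note that $\tr R\le4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limitpos}]
We may assume that $e_\e\not\equiv0$. Write
\[
S_s=G_s*S_\e,\qquad e_s=G_s*e_\e>0,\qquad\Theta=S_s/e_s,\qquad f=\log e_s .
\]
Fix $\zeta=\zeta(x^0)\ge0$ smooth with compact support, and a slab $\Omega$
containing its support. Constants may depend on $\Xi,\delta,\zeta$ and the
energy bound.

\step1 We collect some properties of the heat flow. By the Cauchy-Schwarz
inequality, $e_s(|\nabla f|^2+|\nabla^2f|+|\nabla\Theta|^2)\le
Cs^{-1}G_{2s}*e_\e$. This justifies the integrations by parts below, and shows
that
\begin{equation}\label{fisher}
\int_\Omega e_s\le C,\qquad\int_\Omega e_s|\nabla f|^2\le C/s .
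\end{equation}
The function $f+|x|^2/4s$ is the logarithm of a Laplace transform, and so it is
convex. This gives the matrix Harnack inequality (compare \cite{Ha})
\begin{equation}\label{harnack}
\nabla^2f\ge-I/2s .
\end{equation}
For a $C^2$ function $\Phi(\Theta,f,s)$, a direct computation gives
\begin{multline}\label{ito}
(\partial_s-\Delta)(e_s\Phi)=e_s\big[\Phi_s
-\Phi_{\Theta\Theta}(\nabla\Theta,\nabla\Theta)\\
-2(\Phi_{\Theta f}\nabla\Theta)\cdot\nabla f
-(\Phi_f+\Phi_{ff})|\nabla f|^2\big].
\end{multline}
We take $\Phi=|\Theta|^2$, which is bounded, and integrate against a cutoff in
$x^0$ to obtain
\begin{equation}\label{qv}
\int_0^1\!\!\int_\Omega e_s|\nabla\Theta|^2\,dx\,ds\le C .
\end{equation}
Finally, $e_s\Theta$ is divergence free in both indices, so
$|\Theta\nabla f|+|\Theta^T\nabla f|\le C|\nabla\Theta|$. Since
$1\le(1+r)^{-1}+r$ for $r\ge0$, it follows that
\begin{equation}\label{directions}
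|\nabla f|^2\le\nabla f\cdot R(\Theta)\nabla f+C|\nabla\Theta|^2 .
\end{equation}

\step2 Let $\Lambda=|\log\e|$. Let $\vartheta$ be smooth and nonincreasing,
equal to $1$ on $(-\infty,\frac18]$ and to $0$ on $[\frac14,\infty)$. Define
\[
\beta(\Theta)=(-\Xi:\Theta-\delta)_+^3,\qquad
Z=\frac{f+\frac58\log s}\Lambda,\qquad
\mathcal I(s)=\int\zeta\,e_s\,\beta(\Theta)\,\vartheta(Z).
\]
We claim that for $\e^2\le s_0\le s_1\le1$,
\begin{equation}\label{monotone}
\mathcal I(s_1)\le\mathcal I(s_0)+Cs_1+C\Lambda^{-1/2}.
\end{equation}
Set $w=-\beta(\Theta)\vartheta'(Z)\ge0$. Since $\beta$ is convex, \eqref{ito}
gives
\begin{multline*}
\mathcal I'(s)\le C+\frac1\Lambda\int\zeta we_s
\Big(|\nabla f|^2-\frac5{8s}\Big)
+\frac C\Lambda\int_\Omega e_s
\Big(|\nabla\Theta||\nabla f|+\frac{|\nabla f|^2}\Lambda\Big).
\end{multline*}
We estimate the first integral by \eqref{directions}. Writing
$e_s\nabla f=\nabla e_s$, integrating by parts and using \eqref{harnack}, we
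find that
\[
\int\zeta we_s\,\nabla f\cdot R\nabla f\le\int\zeta we_s\frac{\tr R}{2s}
+C\int_\Omega e_s\Big(1+|\nabla\Theta|+\frac{|\nabla f|}\Lambda\Big)|\nabla f| .
\]
Lemma \ref{algebra} applies wherever $w\ne0$. The term $\frac54$ in that lemma
cancels the term $-5/8s$, and Lemma \ref{positive} controls the rest. Hence
\[
\mathcal I'(s)\le C+\frac C\Lambda\left[\frac{(\e^2/s)^{1/4}}s
+\int_\Omega e_s\Big(|\nabla\Theta|^2+|\nabla\Theta||\nabla f|+|\nabla f|
+\frac{|\nabla f|^2}\Lambda\Big)\right].
\]
By \eqref{fisher}, the integral of $e_s|\nabla f|^2$ over
$(s_0,s_1)\times\Omega$ is at most $C\Lambda$. Together with \eqref{qv} and the
Cauchy-Schwarz inequality, this proves \eqref{monotone}.

\step3 Let $K\ge1$ and $s_0=K^2\e^2$. We show that
\begin{equation}\label{bottom}
\limsup_{\e\to0}\mathcal I(s_0)\le CK^{-2},
\end{equation}
with $C$ independent of $K$. Consider a point $x$ at which $\vartheta(Z)\ne0$.
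There $f\le\frac14\Lambda+\frac54\Lambda$, so
\[
G_{s_0}*T^{00}(x)\le\mu m_\e\e^{-3/2}\le\mu\e^{-7/4}.
\]
Rescale about $x$ so that $\e=1$, which multiplies $T$ and $J$ by $\e^2$. For
fixed $\rho$, the rescaled solution has energy at most $C_{K,\rho}\e^{1/4}$ in
$B_\rho$. We apply Proposition \ref{small} with $\psi^2=G_{K^2}\chi^2$, where
$\chi$ is a standard cutoff for $B_{\rho/2}$ in $B_\rho$, and we estimate the
contribution of $G_{K^2}(1-\chi^2)$ by means of $|S|\le C_0e$. Dividing by
$m_\e$ and returning to the original variables, we obtain
\[
(-\Xi:S_{s_0}-\delta e_{s_0})_+(x)\le(k*e_\e)(x).
\]
Here $k\ge0$ is a kernel independent of $x$, with
\[
\int k\le C\int_{\R^4\setminus B_{\rho/2}}G_{K^2}+C(K^{-2}+\rho^{-2})
+C_{K,\rho}\,\e^{1/4}.
\]
Since $e_s\beta(\Theta)\le C(-\Xi:S_s-\delta e_s)_+$, it follows that
$\mathcal I(s_0)\le C\int k$. Letting $\e\to0$ and then $\rho\to\infty$ proves
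\eqref{bottom}.

\step4 For fixed $s_1$, the function $e_{s_1}$ is bounded uniformly in $\e$, so
$\vartheta(Z)\equiv1$ at $s=s_1$ when $\e$ is small. We combine
\eqref{monotone} and \eqref{bottom}, let $K\to\infty$, and use H\"older's
inequality and Fatou's lemma to find that
\[
\int\zeta\,\big(G_{s_1}*(-\Xi:\bar S-\delta\bar S^{00})\big)_+\le Cs_1^{1/3}.
\]
Letting $s_1\to0$ gives $\Xi:\bar S\ge-\delta\bar S^{00}$ on $\{\zeta>0\}$. As
$\zeta$ and $\delta$ are arbitrary, the proof is complete.
\end{proof}

\section{String fluids: weighted energy estimates}\label{S:unique}

In this section we prove

\begin{prop}\label{unique}
Let $\nu$ be a string fluid whose tensor $S$ equals $S_\Gamma$ in $\{x^0<0\}$.
Then $S=S_\Gamma$ outside $\cC^+(\Sigma)$.
\end{prop}

Let $\cZ\subset\{x^0\ge0\}$ be the support of $S-S_\Gamma$. We call $x\in\cZ$
{\em minimal} if $\cZ\cap\cC^-(x)=\{x\}$. For any $x\in\cZ$, a point that
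minimizes $x^0$ on the compact set $\cZ\cap\cC^-(x)$ is minimal. So every point
of $\cZ$ lies in the future of a minimal point, and the proposition follows from
the next two lemmas.

\begin{lem}\label{regular}
A minimal point lies on $\Gamma$ and is not regular.
\end{lem}

\begin{lem}\label{cusp}
A minimal point is not a wide cusp.
\end{lem}

\subsection{Regular points}
\begin{proof}[Proof of Lemma \ref{regular}]
Translate the minimal point to the origin, and suppose that it is regular or
does not lie on $\Gamma$.

\step1 Near the origin there are smooth null fields $P_0=(1,p_0)$ and
$Q_0=(1,q_0)$ such that
\[
\nabla_{P_0}Q_0=\nabla_{Q_0}P_0=0,\qquad (p,q)=(p_0,q_0)\quad
\nu_\Gamma\text{-a.e.}
\]
If $0\notin\Gamma$, take constant fields. Otherwise choose a linear map
$\Pi:\R^{1+3}\to\R^2$ such that $\Pi\circ H$ is a local diffeomorphism. Define
functions $u(x),v(x)$ by $\Pi H(u,v)=\Pi x$, and set $p_0=b'(v)$, $q_0=a'(u)$.
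Then $\Pi P_0=2\partial_v(\Pi H)$, so $\nabla_{P_0}u=0$. Similarly
$\nabla_{Q_0}v=0$.

\step2 Write $x=(x^0,x')$. For small $r,\delta>0$ let
\[
g=2\delta-x^0-\sqrt{|x'|^2+\delta^2},\qquad\Omega=\{g>0,\ x^0>-r\}.
\]
This is a neighborhood of the origin, and $\nabla_Pg\le0$ for all $p\in S^2$. By
minimality, if $r$ is fixed and $\delta$ is small, then $S=S_\Gamma$ near
$\bar\Omega\cap\{x^0\le-r/2\}$. The integrals of
$|q-q_0|^2=-2\eta(Q_0,Q)$ and $|p-p_0|^2$ over subsets of spacetime depend only
on $S$. Hence $(p,q)=(p_0,q_0)$ $\nu$-a.e.\ on that set.

Let $\chi=\vartheta(x^0)e^{-Kx^0}g_+^2$, where $\vartheta$ increases from $0$ to
$1$ on $(-r,-r/2)$. We use $X=\chi Q_0$ in the first identity in \eqref{fluid}.
Since $|q_0|=1$ and $\nabla_{P_0}q_0=0$,
\[
\eta(\nabla_PQ_0,Q)=(q-q_0)\cdot\nabla_{P-P_0}q_0 .
\]
Also $\nabla_P\chi\le-K\chi$ where $x^0\ge-r/2$. Therefore
\[
K\int\chi|q-q_0|^2\,d\nu\le C\int\chi|p-p_0||q-q_0|\,d\nu .
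\]
We add the same estimate with $p$ and $q$ exchanged and take $K$ large. It
follows that $(p,q)=(p_0,q_0)$ $\nu$-a.e.\ in $\Omega$.

\step3 Thus $S-S_\Gamma=w\,P_0\otimes Q_0$ in $\Omega$ for a signed measure $w$,
and $\operatorname{div}(wP_0)=0$. So $w$ is transported by the flow of $P_0$.
Backward trajectories from $\Omega$ remain in $\Omega$ until they reach
$\{x^0<-r/2\}$, where $w=0$. Hence $w=0$ in $\Omega$, which contradicts
$0\in\cZ$.
\end{proof}

\subsection{Cusps}
\begin{proof}[Proof of Lemma \ref{cusp}]
Suppose that a wide cusp is minimal. After translations and a rotation, it is
the origin, it corresponds to $u=v=0$, and $a'(0)=b'(0)=(0,0,1)$. We write
$\cC=\cC^+(0)$.

\step1 We first show that $\cZ\subset\cC$ near the origin. If $x_j\in\cZ$ and
$x_j\to0$, choose minimal points $x_j'\in\cC^-(x_j)$. They are bounded, and any
limit point lies in $\cZ\cap\cC^-(0)=\{0\}$. By Lemma \ref{regular} and the
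definition of a cusp, $x_j'=0$ for large $j$. This proves the claim.

We use the coordinates
\[
\tau=x^0+x^3,\qquad y=(x^1,x^2),\qquad\xi=x^0-x^3,
\]
in which $\cC=\{\tau\ge0,\ \xi\ge0,\ |y|^2\le\tau\xi\}$. From now on we work in
$\{\tau\le\tau_0,\ \xi\le\delta\}$, where $\delta$ and then $\tau_0$ are small.
Since $S=S_\Gamma$ outside $\cC$,
\begin{equation}\label{cone}
\int_\cC\eta(\nabla_PX,Q)\,d\nu=\int_\cC\eta(\nabla_PX,Q)\,d\nu_\Gamma
\end{equation}
for every $X$ that is $C^1$ near $\cC$ and vanishes for $\tau\ge\tau_0$ and for
$\xi\ge\delta$. The same holds with $P$ and $Q$ exchanged. We fix a smooth
nonincreasing $\chi(\xi)$, equal to $1$ for $\xi\le\delta/2$ and to $0$ for
$\xi\ge\delta$.

For $U\in\R^2$, let $N(U)$ be the null vector with $(\tau,y,\xi)$ components
$(1,U,|U|^2)$. The only other null direction is $n=2\partial_\xi$. We have
$P^\tau,P^\xi\ge0$ and $P^\tau+P^\xi=2$. If $P\ne n$, then $P=P^\tau N(\hat p)$
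for some $\hat p\in\R^2$, and
\begin{equation}\label{square}
P^\xi=P^\tau|\hat p|^2,\qquad-2\eta(N(U),P)=P^\tau|\hat p-U|^2 .
\end{equation}
We define $\hat q$ from $Q$ in the same way.

\step2 We describe the string near the cusp. It is the sum of the null curves
$\frac12(u,a(u))$ and $\frac12(v,b(v))$, which we may take to pass through the
origin. Parametrize them by their $\tau$ coordinates $\sigma_+$ and $\sigma_-$.
Their tangents are $N(U(\sigma_+))$ and $N(V(\sigma_-))$, where $U(0)=V(0)=0$,
$U'(0)=\sfa/2$ and $V'(0)=\sfb/2$. Since $c_0$ is unchanged by a common scaling,
we rename these last two vectors $\sfa$ and $\sfb$. With
$r=|\sigma_+|+|\sigma_-|$, the string is given by
\[
\tau=\sigma_++\sigma_-,\qquad
y=\tfrac12(\sfa\sigma_+^2+\sfb\sigma_-^2)+O(r^3),\qquad\xi=O(r^3).
\]
By linear independence, $|y|\ge cr^2$. On $\Gamma\cap\cC$ we have
$|y|^2\le\tau\xi$, and therefore
\begin{equation}\label{onGamma}
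r\le C\tau,\qquad\xi\le C\tau^3,\qquad P^\xi+Q^\xi\le C\tau^2 .
\end{equation}
In particular $\nu_\Gamma(\cC\cap\{\tau\le s\})\le Cs^2$, and $\chi=1$ near
$\Gamma\cap\cC$.

\step3 We claim that for small $s$, with all integrals taken over
$\cC\cap\{\tau\le2s\}$,
\begin{equation}\label{apriori}
\begin{gathered}
\int\chi P^\tau Q^\tau d\nu\le Cs^2,\qquad
\int\chi(P^\tau Q^\xi+P^\xi Q^\tau)\,d\nu\le Cs^4,\\
\int\chi\,\xi\,P^\tau Q^\tau d\nu\le Cs^5 .
\end{gathered}
\end{equation}
Let $g(\tau)$ be smooth, with $g'=-1$ on $[0,2s]$, $-2\le g'\le0$, and $g=0$ for
$\tau\ge3s$. Apply \eqref{cone} with $\eta(X,Q)$ equal to $g\chi Q^\tau$ or
$g\chi Q^\xi$, and likewise with $P$ and $Q$ exchanged. Both terms in
$\nabla_P(g\chi)=g'\chi P^\tau+g\chi'P^\xi$ are nonpositive, and the right side
of \eqref{cone} is estimated by \eqref{onGamma}. This gives the first two
bounds. For the third, take $\eta(X,Q)=g\chi\xi Q^\tau$. The only new term is
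$\int g\chi P^\xi Q^\tau d\nu$, which is at most $Cs\cdot s^4$ by the second
bound.

\step4 Next we construct comparison fields. Define $k\in\R^2$ by $k\cdot\sfa=1$
and $k\cdot\sfb=-1$, and set $z=k\cdot y$, $\zeta=z/\tau^2$. Consider the system
\begin{equation}\label{system}
\big(\partial_\tau+(k\cdot p_0)\partial_z\big)q_0=0,\qquad
\big(\partial_\tau+(k\cdot q_0)\partial_z\big)p_0=0
\end{equation}
for $\R^2$-valued functions of $(\tau,z)$. One checks that it has the exact
solution
\begin{equation}\label{affine}
q_0=\sfa\Big(\frac\tau2+\frac z\tau\Big),\qquad
p_0=\sfb\Big(\frac\tau2-\frac z\tau\Big).
\end{equation}
We correct this so that it agrees with the string. On $\Gamma$, write
$\sigma_\pm=\tau(\frac12\pm\varsigma)$. Then $\zeta=\varsigma+\tau
g_0(\tau,\varsigma)$, where $g_0$ is smooth up to $\tau=0$. By \eqref{onGamma}
there is $R\ge1$ such that $|\zeta|<R$ on $\Gamma\cap\cC\cap\{\tau>0\}$. For
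small $\tau$ and $|\zeta|\le R+2$ we can solve for $\varsigma$, and we obtain
\[
U(\sigma_+)=\sfa\tau(\tfrac12+\zeta)+\tau^2g_1(\tau,\zeta),\qquad
V(\sigma_-)=\sfb\tau(\tfrac12-\zeta)+\tau^2g_2(\tau,\zeta),
\]
with $g_1,g_2$ smooth up to $\tau=0$. These functions of $(\tau,z)$ also solve
\eqref{system}, because $\partial_{\sigma_-}(\tau,z)=(1,k\cdot V)$ and
$\partial_{\sigma_+}(\tau,z)=(1,k\cdot U)$.

Now redefine $q_0,p_0$ by adding $\tau^2\vartheta(\zeta)g_1$ and
$\tau^2\vartheta(\zeta)g_2$ to \eqref{affine}, where $\vartheta$ is smooth,
equal to $1$ for $|\zeta|\le R+1$ and to $0$ for $|\zeta|\ge R+2$. Then
$(\hat p,\hat q)=(p_0,q_0)$ on $\Gamma\cap\cC$, and uniformly in $z$,
\begin{equation}\label{dz}
\partial_zq_0=\sfa/\tau+O(1),\qquad\partial_zp_0=-\sfb/\tau+O(1).
\end{equation}
The left sides of \eqref{system} are $O(\tau)$, and they vanish unless
$R+1\le|\zeta|\le R+2$. They are therefore $O(\tau\varrho)$, where
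$\varrho:=(|\zeta|-R)_+$.

\step5 For $\hat p,\hat q\in\R^2$ and $\kappa>0$, set
\[
\mathsf x=\frac{\hat q-q_0}{\sqrt{|\sfa|}},\qquad
\mathsf y=\frac{\hat p-p_0}{\sqrt{|\sfb|}},\qquad
\Phi_1=|\mathsf x|^2+\kappa\tau^2\varrho^2,\qquad\Phi_2=|\mathsf y|^2 .
\]
Fix $c$ with $\max\{c_0,2\}<c<3$. This is where we use that the cusp is wide. We
claim that if $\kappa$ and then $\tau_0$ are small,
\begin{equation}\label{key}
(\partial_\tau+\hat p\cdot\nabla_y)\Phi_1
+(\partial_\tau+\hat q\cdot\nabla_y)\Phi_2\le\frac c\tau(\Phi_1+\Phi_2).
\end{equation}
By Step 4, the terms $|\mathsf x|^2$ and $|\mathsf y|^2$ contribute
\[
\frac2\tau\,\mathsf x\cdot M\mathsf y
+O\big(|\mathsf x||\mathsf y|+\tau\varrho(|\mathsf x|+|\mathsf y|)\big)
\]
to the left side, where
\[
M\mathsf y=\sqrt{|\sfa||\sfb|}\Big(\frac{\sfb\cdot\mathsf y}{|\sfb|}\,k
-(k\cdot\mathsf y)\frac{\sfa}{|\sfa|}\Big).
\]
To compute the norm of $M$, identify $\R^2$ with $\mathbb C$ so that
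$\sfa=|\sfa|e^{i\theta/2}$ and $\sfb=|\sfb|e^{-i\theta/2}$. Then
\begin{gather*}
M\mathsf y=i\sqrt{|\sfa||\sfb|}\big(e^{i\theta/2}(\operatorname{Im}k)\,\mathsf y
-\sin(\theta/2)\,k\,\bar{\mathsf y}\big),\\
\operatorname{Im}k=\frac{|\sfa|+|\sfb|}{2|\sfa||\sfb|\sin(\theta/2)},\qquad
|k|=\frac{|\sfa+\sfb|}{|\sfa||\sfb|\sin\theta}.
\end{gather*}
The operator norm is the sum of the moduli of the two coefficients, which is
$c_0$. Next,
\[
(\partial_\tau+\hat p\cdot\nabla_y)\zeta
=-\frac{\zeta+\frac12+O(\tau)}\tau+\frac{k\cdot(\hat p-p_0)}{\tau^2}.
\]
Where $\varrho>0$, the first term on the right has the sign of $-\zeta$. Hence
\[
(\partial_\tau+\hat p\cdot\nabla_y)(\tau^2\varrho^2)
\le2\tau\varrho^2+C\varrho|\mathsf y| .
\]
Altogether, the left side of \eqref{key} is at most
\[
\big(\max\{c_0,2\}+C\sqrt\kappa+C\tau/\sqrt\kappa\big)
\frac{\Phi_1+\Phi_2}\tau ,
\]
and the claim follows.

\step6 By \eqref{square}, $Q^\tau\Phi_1=\eta(X_1,Q)$ and
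$P^\tau\Phi_2=\eta(X_2,P)$ for the vector fields
\[
X_1=-\frac2{|\sfa|}N(q_0)-\kappa\tau^2\varrho^2\,n,\qquad
X_2=-\frac2{|\sfb|}N(p_0),
\]
which are $C^1$ for $\tau>0$. Define the relative energy
\[
\mathcal R=P^\tau\eta(X_1,Q)+Q^\tau\eta(X_2,P)\ge0 .
\]
Multiplying \eqref{key} by $P^\tau Q^\tau$, we get
\begin{equation}\label{key2}
\eta(\nabla_PX_1,Q)+\eta(\nabla_QX_2,P)\le c\,\mathcal R/\tau .
\end{equation}
By continuity this also holds when $P$ or $Q$ equals $n$. In $\cC$ we have
\[
|p_0|^2+|q_0|^2+\tau^2\varrho^2\le C(\tau^2+|y|^2/\tau^2)\le C(\tau^2+\xi/\tau).
\]
So \eqref{apriori} implies that
\begin{equation}\label{release}
\int_{\cC\cap\{s\le\tau\le2s\}}\chi\,\mathcal R\,d\nu\le Cs^4 .
\end{equation}

Let $0\le\gamma\in C_c^\infty(0,\tau_0)$. We use $\tau^{-c}\gamma(\tau)\chi X_1$
in \eqref{cone} and $\tau^{-c}\gamma(\tau)\chi X_2$ in its counterpart, and add.
The right sides vanish, since $\Phi_1$ and $\Phi_2$ vanish to second order on
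$\Gamma\cap\cC$. The terms containing $\chi'$ are nonpositive. By \eqref{key2},
\[
\int_\cC\tau^{-c}\gamma'(\tau)\,\chi\,\mathcal R\,d\nu\ge0 .
\]
Choose $\gamma$ to rise from $0$ to $1$ on $[s,2s]$, with $\gamma'\le2/s$, and
then to follow a fixed nonincreasing profile. By \eqref{release}, the rising
part contributes at most $Cs^{3-c}$, which tends to $0$ with $s$. As the profile
is arbitrary, $\mathcal R=0$ $\nu$-a.e.\ in
$\cC\cap\{0<\tau<\tau_0,\ \xi<\delta/2\}$.

\step7 Where $\mathcal R=0$, either $(\hat p,\hat q)=(p_0,q_0)$ or $P=Q=n$.
Hence for $0<\tau<\tau_0$ and $\xi<\delta/2$,
\[
S-S_\Gamma=w\,N(p_0)\otimes N(q_0)+w'\,n\otimes n,
\]
where the measures $w,w'$ are supported in $\cC$. The $\tau$ component of the
conservation law says that $\operatorname{div}(wN(p_0))=0$. Since $N(p_0)$ is
smooth and nowhere zero, $|w|$ satisfies the same equation, as one sees by
straightening the field. We test it with $\gamma(\tau)\chi(4\xi)$, for $\gamma$
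as in Step 6. The derivative of $\chi$ again has the favorable sign, and by
\eqref{apriori} the rising part of $\gamma$ contributes at most $Cs$. Thus $w=0$
near the origin.

Letting $s\to0$ in \eqref{apriori} shows that $P^\tau=Q^\tau=0$ $\nu$-a.e.\ on
$\cC\cap\{\tau=0\}$ near the origin, and $\nu_\Gamma$ gives this set no mass.
Consequently $S-S_\Gamma=w'\,n\otimes n$ in a full neighborhood of the origin,
with $w'$ supported in $\cC$. The conservation law now gives $\partial_\xi w'=0$.
Since $w'=0$ for $\xi<0$, it vanishes near the origin. This contradicts
$0\in\cZ$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:proof}

\begin{proof}[Proof of part {\rm(1)}]
By Theorem \ref{compact}, along any subsequence we can extract a further one for
which $S_\e$ converges to the tensor $S$ of a string fluid $\nu$. The energy
bound shows that $\nu$ gives no mass to $\{x^0=0\}$. For
$X\in C_c^1(\R^{1+3};\R^{1+3})$,
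\[
\int_{\{x^0>0\}}S_\e^{\alpha\beta}\partial_\alpha X_\beta
=-\int_{\{x^0=0\}}S_\e^{0\beta}X_\beta ,
\]
and similarly in the other index. By \eqref{close}, the boundary terms converge
to those of $S_\Gamma$. Hence the measure equal to $\nu$ for $x^0>0$ and to
$\nu_\Gamma$ for $x^0<0$ is a string fluid. Proposition \ref{unique} gives
$S=S_\Gamma$ in $\{x^0>0\}\setminus\cC^+(\Sigma)$. As the limit there is unique,
the whole family converges.

If $\Sigma\subset\{x^0\ge t_*\}$, we have convergence in $\{0<x^0<t_*\}$. By the
conservation laws, the integrals of $S_\e^{0\beta}$ and $S_\e^{\alpha0}$ against
a smooth test function on $\R^3$ are Lipschitz in time, uniformly in $\e$. So
\eqref{close} holds at every $t\in[0,t_*]$.
\end{proof}

\begin{proof}[Proof of part {\rm(2)}]
Fix $0<\kappa\le1$ and $m$ with $\cE_m/m\le\mu+\kappa$, and let $U$ be given by
Lemma \ref{almostmin}. Constants that depend on $U$ are denoted $C_U$.

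\step1 In a spacetime neighborhood of the initial curve, let $Y=(Y^1,Y^2)$ be
the normal coordinates of \cite[Section 1.4]{CJ}. Thus $Y$ vanishes exactly on
$\Gamma$, and $dY^1,dY^2$ are Minkowski orthonormal there. Pull back $U$ by
$Y/\e$. For $|Y|\ge C_U\e$ the result has $|\vp|=1$, $D\vp=0$ and $F=0$, so we
can use $\vp$ to glue it to the trivial vacuum outside a tube. Every line bundle
over $\R^3$ is trivial. We therefore obtain smooth Cauchy data
$(\vp,A_i,D_0\vp,F_{0i})$ on $\{x^0=0\}$, whose energy is supported in a tube of
radius $C_U\e$. In this tube,
\begin{align*}
\e^2T_{\alpha\beta}&=T^U_{ab}\,\partial_\alpha Y^a\partial_\beta Y^b
-e^\nu(U)\big(\eta_{\alpha\beta}-\partial_\alpha Y^a\partial_\beta Y^a\big)
+O(C_U\e),\\
\e^2\omega&=\omega_{12}(U)\,dY^1\wedge dY^2,
\end{align*}
where quantities depending on $U$ are evaluated at $Y/\e$. On $\Gamma$, the
tangential metric $\eta-dY^a\otimes dY^a$ equals
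$|h_\sigma|^{-2}(H_\sigma\otimes H_\sigma-H_t\otimes H_t)$. The volume element
at time $0$ is $(|h_\sigma|^2+O(|Y|))\,d\sigma\,dY$. We choose the orientation
of $Y$ so that $J^{0i}$ points along $h_\sigma$. Then by \eqref{virial}, the two
sides of \eqref{close} at $t=0$ differ by at most $C\sqrt\kappa+o(1)$ when
tested against functions bounded in $C^1$.

\step2 It remains to enforce Gauss's law. Its residual
$r=\e^2\partial_iF_{0i}-j_0$ is supported in the tube, where
\[
r=\e^{-1}r_a(Y/\e)\,\partial^0Y^a+O(C_U),\qquad
(r_1,r_2)=(j_1-\partial_2F_{12},\ j_2+\partial_1F_{12})(U).
\]
Let $\|\psi\|_*^2=\int_{\R^3}\e^2|\nabla\psi|^2+|\vp|^2\psi^2$. Since $|\vp|=1$
outside the tube, the Poincar\'e inequality on cross-sections gives
$\|\psi\|_2\le C_U\|\psi\|_*$. On each cross-section we apply \eqref{maxwell},
with $w$ the product of $\psi$, a fixed cutoff in $Y$, and the value of
$\partial^0Y$ on $\Gamma$. This yields
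\[
\Big|\int r\psi\Big|\le(C\sqrt\kappa+C_U\e)\|\psi\|_* .
\]
So the smooth solution $\psi\in H^1(\R^3)$ of $(-\e^2\Delta+|\vp|^2)\psi=r$
satisfies $\|\psi\|_*\le C\sqrt\kappa+C_U\e$. Let $\chi\in C_c^\infty(\R^3)$
equal $1$ near the initial curve. We add $\partial_i(\chi\psi)$ to $F_{0i}$, and
\[
i\big(\chi\psi+2\e^2\nabla\chi\cdot\nabla\psi+\e^2\psi\Delta\chi\big)\vp
\]
to $D_0\vp$. The new data satisfy Gauss's law, and their energy density has
compact support. The left side of \eqref{close} changes by at most
$C\sqrt\kappa+o(1)$ in $L^1$.

\step3 Finally, take $\kappa=\kappa_j\to0$, and use the $j$th construction for
$\e_{j+1}<\e\le\e_j$. If $\e_j$ decreases quickly enough, then
$m_\e\le\e^{-1/4}$ and the corresponding solutions are close to $\Gamma$ at time
$0$. If $\mu=\cE_m/m$, the same $m$ serves for every $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{alltime}]
We start from one of the loops of Burden \cite{Bu}. Let $L=2\pi$ and
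\[
a'(u)=(\sin u,\ 0,\ \cos u),\qquad
b'(v)=\big(0,\ \sin(2v-1),\ \cos(2v-1)\big).
\]
A self-intersection would require $a(u+d)-a(u)=b(v)-b(v-d)$ for some
$0<d\le\pi$. This is impossible, since
\begin{equation}\label{chords}
|a(u+d)-a(u)|>|b(v)-b(v-d)| ,
\end{equation}
the two sides being $2\sin(d/2)$ and $\sin d$. The curves $a'$ and $b'$ meet at
$(0,0,\pm1)$. There $\sfa\perp\sfb$, $|\sfa|=1$ and $|\sfb|=2$, so
$c_0=(3+\sqrt5)/2<3$. The cusps occur at times in $\frac14+\frac\pi4\Z$, and so
not at time $0$. Thus the initial curve is regular and $\Sigma$ is empty.

These properties persist under small $C^2$ perturbations. For the cusps this
follows from transversality and periodicity. For $d$ bounded away from $0$,
\eqref{chords} persists by compactness. For small $d$ we use the identity
\[
|a(u+d)-a(u)|^2=d^2-\frac12\int_u^{u+d}\!\!\int_u^{u+d}|a'(s)-a'(s')|^2\,ds\,ds'
\]
and its analog for $b$. After the perturbation we still have
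$|a'(s)-a'(s')|\le\frac54|s-s'|$, and $|b'(s)-b'(s')|\ge\frac32|s-s'|$ for
$|s-s'|$ below a fixed threshold. This gives \eqref{chords}. The corollary now
follows from Theorem \ref{main}.
\end{proof}

\end{document}
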